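\documentclass[oneside,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Ker}{Ker}
\numberwithin{equation}{section}

\begin{document}
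\title{Enochs' conjecture and measurable cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Enochs' conjecture predicts that every covering class of modules is closed under direct limits. We show that it is false unless there is a proper class of measurable cardinals. In particular, it fails in G\"odel's constructible universe, and it cannot be proved in ZFC. The counterexamples are obtained by dualising the Bongartz construction for partial silting modules. Conversely, given a proper class of measurable cardinals, we prove the conjecture for all classes closed under extensions and for all classes closed under direct products. For the latter classes, the conjecture is thus equivalent to this large cardinal axiom. For cotorsion pairs it is independent of ZFC, relative to the consistency of large cardinals.
\end{abstract}
\maketitle

\section{Introduction}

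Approximations allow one to study arbitrary modules by means of a chosen subcategory. They are most useful when they are minimal, since minimal approximations are unique up to isomorphism. For modules of finite length, minimality can always be achieved by discarding a direct summand. For large modules this is no longer so, and it is a basic problem to explain when minimal approximations exist.

Large tilting and silting modules are a major source of approximations. Angeleri H\"ugel, Marks and Vit\'oria (\cite{AMV}) attach to a map $\sigma$ between projective modules the class $\mathscr{D}_\sigma$ of all modules $M$ such that $\Hom_A(\sigma,M)$ is surjective. When $\sigma$ presents a partial silting module, a pushout along a direct sum of copies of $\sigma$ yields a left $\mathscr{D}_\sigma$-approximation of the ring, and with it a Bongartz complement. The dual classes $\mathscr{C}_\sigma$, defined by the surjectivity of $\Hom_A(M,\sigma)$, appear in cosilting theory, where $\sigma$ is a map between injective modules (\cite{BP}). In this paper we allow $\sigma$ to be more general, and we ask when the dual Bongartz construction gives \emph{minimal} right approximations, also known as covers.

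The standard way of obtaining covers is a theorem of Enochs (\cite{E}): a class which provides right approximations and is closed under direct limits is a covering class. This result underlies the existence of flat covers (\cite{BEE}). \emph{Enochs' conjecture} asserts the converse: over any ring, every covering class is closed under direct limits (see \cite[Section 5.4]{GT}). For the class of projective modules this is Bass' characterisation of perfect rings (\cite{B}). Angeleri H\"ugel, \v{S}aroch and Trlifaj (\cite{AST}) proved the conjecture for the left class of every cotorsion pair whose right class is closed under direct limits, which includes all tilting cotorsion pairs. An elementary approach to their result is due to Bazzoni, Positselski and \v{S}\v{t}ov\'\i\v{c}ek (\cite{BPS}). \v{S}aroch (\cite{S2}) treated the classes $\Add(M)$, and Bazzoni and \v{S}aroch (\cite{BS}) the classes of modules filtered by a given set. In both cases the conjecture holds under a bound on the size of the modules involved, and it is consistent with ZFC that no bound is needed.

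We show that Enochs' conjecture implies the existence of a proper class of measurable cardinals (Theorem \ref{counterexample}). If there are no measurable cardinals, as is the case in the constructible universe, then it fails already over the first Weyl algebra and over a hereditary algebra of dimension five. The counterexamples are classes $\mathscr{C}_\sigma$. Their covers come from the dual Bongartz construction, and they are minimal because the kernel of $\sigma$ is a slender brick.

Large cardinals are not merely an artefact of these examples. Assuming a proper class of measurable cardinals, we prove that every covering class closed under extensions or under direct products is closed under direct limits (Theorem \ref{positive}). There is no restriction on the ring, and the class need not be generated by a set. Consequently, Enochs' conjecture for classes closed under direct products is \emph{equivalent} to the existence of a proper class of measurable cardinals (Theorem \ref{equivalence}). The same axiom implies that every perfect cotorsion pair is closed. The conjecture for cotorsion pairs also depends on set theory: it fails if there is a strongly compact cardinal but only a set of measurable cardinals (Theorem \ref{cotorsion example}). We do not decide whether large cardinals imply the conjecture for classes with neither closure property.

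Section 2 collects the facts on covers and ultrafilters that we need. In Section 3 we give a criterion for a universal extension to be a cover, and we construct the counterexamples. Section 4 contains the positive results. There we examine the cover of a direct sum indexed by a measurable cardinal, and we use it to control unions of chains of direct summands.

\section{Preliminaries}

We work in ZFC, and any further set-theoretic assumption is stated explicitly. Rings have a unit, $\Mod(A)$ is the category of right modules over a ring $A$, and classes of modules are closed under isomorphism. We write $M^I$ and $M^{(I)}$ for the product and the direct sum of copies of $M$ indexed by a set $I$, and ${}^{\perp_1}M$ for the class of modules $N$ with $\Ext^1_A(N,M)=0$. An ordinal is identified with the set of smaller ordinals.

\subsection{Covers}
A homomorphism $f:M\to N$ is called \textbf{radical} if $1_N-fg$ is invertible for all $g:N\to M$. The radical maps form a two-sided ideal of $\Mod(A)$ (\cite{K}). We write $f\equiv f'$ if $f-f'$ is radical. If $f\equiv f'$ and $f$ is an isomorphism, then so is $f'$. A module with a radical automorphism is zero.

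\begin{definition}
Let $\Xcal$ be a class of modules. A map $\pi:X\to M$ with $X$ in $\Xcal$ is an \textbf{$\Xcal$-precover} if every map from a module in $\Xcal$ to $M$ factors through $\pi$. It is an \textbf{$\Xcal$-cover} if, in addition, every endomorphism $f$ of $X$ with $\pi f=\pi$ is an automorphism. The class $\Xcal$ is \textbf{covering} if every module has an $\Xcal$-cover.
\end{definition}

Covers are not required to be surjective. The following properties are standard.

\begin{lemma}\label{covers}
Let $\Xcal$ be a covering class and let $\pi:X\to M$ be an $\Xcal$-cover with kernel $K$.
\begin{enumerate}
\item The inclusion $K\to X$ is radical. Hence $\pi f=\pi f'$ implies $f\equiv f'$.
\item If $f\in\End_A(X)$ and $\pi f=\tau\pi$ for an automorphism $\tau$ of $M$, then $f$ is an automorphism, and it restricts to an automorphism of $K$.
\item Every $\Xcal$-precover of $M$ is isomorphic to a map $(\pi,0):X\oplus X'\to M$.
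\item $\Xcal$ is closed under direct sums and direct summands.
\item If $\Xcal$ is closed under extensions, then $\Ext^1_A(\Xcal,K)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For any $g:X\to K$ we have $\pi(1-g)=\pi$.

(2) Choose $f'$ with $\pi f'=\tau^{-1}\pi$. Then $ff'$ and $f'f$ are automorphisms, hence so is $f$. Moreover, $f^{-1}(K)=\Ker(\tau\pi)=K$.

(3) The precover and $\pi$ factor through each other, and the resulting endomorphism of $X$ is invertible.

(4) If $M$ is a direct summand of a direct sum of modules in $\Xcal$, then $\pi$ has a section $s$. Since $s\pi$ is an automorphism, $\pi$ is an isomorphism.

Statement (5) is Wakamatsu's lemma, see \cite[Lemma 2.1.1]{X}.
\end{proof}

\subsection{Measurable cardinals}
Our reference is \cite[Chapters 10, 17 and 20]{J}. A filter is \textbf{$\kappa$-complete} if it is closed under intersections of fewer than $\kappa$ members. An uncountable cardinal $\kappa$ is \textbf{measurable} if it carries a non-principal $\kappa$-complete ultrafilter. An uncountable regular cardinal $\kappa$ is \textbf{strongly compact} if every $\kappa$-complete filter on any set extends to a $\kappa$-complete ultrafilter.

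A measurable cardinal $\kappa$ is inaccessible. In particular, it is regular, and $\kappa^\nu=\kappa$ for all cardinals $0<\nu<\kappa$. If $\lambda$ is infinite and no measurable cardinal is larger than $\lambda$, then every $\lambda^+$-complete ultrafilter is principal. By a theorem of Scott, there are no measurable cardinals in the constructible universe. We will consider the following axiom.
\begin{enumerate}
\item[(PM)] There is a proper class of measurable cardinals.
\end{enumerate}

\section{Covering classes which are not closed under direct limits}

We first show that a universal extension by copies of a module $K$ is minimal if the powers of $K$ admit only the obvious maps to $K$. We then find such modules and derive the counterexamples. All rings in this section are $\Qbb$-algebras.

\subsection{Minimal universal extensions}
We consider the following condition on a module $K$.
\begin{enumerate}
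\item[(S)] For every set $I$, the $\Qbb$-vector space $\Hom_A(K^I,K)$ is spanned by the projections $p_i$, $i\in I$.
\end{enumerate}
For a homomorphism $\sigma$ we set
$$\mathscr{C}_\sigma:=\{M\in\Mod(A)\mid \Hom_A(M,\sigma)\text{ is surjective}\}.$$
The construction in the next proof is dual to that of the Bongartz complement in \cite[Section 3.2]{AMV}.

\begin{proposition}\label{universal}
Let $K$ be a module satisfying \textup{(S)}.
\begin{enumerate}
\item Let $0\to K\to E\stackrel{\sigma}{\to}L\to 0$ be an exact sequence such that $\Hom_A(K^I,L)=0$ for all sets $I$. Then $\mathscr{C}_\sigma$ is a covering class.
\item If $\Ext^1_A(K^I,K)=0$ for all sets $I$, then ${}^{\perp_1}K$ is a covering class.
\end{enumerate}
In both cases the covers are surjective and their kernels are powers of $K$.
\end{proposition}
\begin{proof}
In case (1), let $\Ecal(M)$ be the image of the connecting map $\Hom_A(M,L)\to\Ext^1_A(M,K)$. In case (2), let $\Ecal(M)=\Ext^1_A(M,K)$. Then $\Ecal$ is a $\Qbb$-linear subfunctor of $\Ext^1_A(-,K)$, and the class in question is $\Xcal=\{M\mid\Ecal(M)=0\}$.

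Given a module $M$, choose a basis $(\xi_i)_{i\in I}$ of $\Ecal(M)$. It defines an element $\xi$ of $\Ext^1_A(M,K^I)\cong\Ext^1_A(M,K)^I$, represented by a sequence
$$0\longrightarrow K^I\longrightarrow X\stackrel{\pi}{\longrightarrow}M\longrightarrow 0.$$
Since $\pi^*\xi=0$, the map $\pi^*:\Ecal(M)\to\Ecal(X)$ is zero. It is also surjective. In case (1) this holds because every map $X\to L$ vanishes on $K^I$ and so factors through $\pi$. In case (2) it follows from the long exact sequence. Hence $X$ lies in $\Xcal$.

If $h:Y\to M$ is a map with $Y$ in $\Xcal$, then all $h^*\xi_i$ lie in $\Ecal(Y)=0$. Thus $h^*\xi=0$, and $h$ factors through $\pi$.

Finally, let $f$ be an endomorphism of $X$ with $\pi f=\pi$. It restricts to an endomorphism $g$ of $K^I$ with $g_*\xi=\xi$. By (S), each $p_ig$ is a finite sum $\sum_jc_{ij}p_j$ with $c_{ij}\in\Qbb$. Then $\xi_i=\sum_jc_{ij}\xi_j$, and linear independence gives $p_ig=p_i$ for all $i$. So $g=1$, and $f$ is an automorphism by the five lemma.
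\end{proof}

\subsection{Slender modules}
Let $\lambda$ be an infinite cardinal. We say that a module $N$ is \textbf{$\lambda$-slender} if every homomorphism $\prod_{i\in I}M_i\to N$ with $|I|\leq\lambda$ factors through the projection onto finitely many factors. If this holds for all sets $I$, we call $N$ \textbf{totally slender}. The next lemma is a version of a classical theorem of \L o\'s, and the first part of Lemma \ref{slender} is the usual counting argument for slenderness; compare \cite[Chapter III]{EM}.

\begin{lemma}\label{los}
If no measurable cardinal is larger than $\lambda$, then every $\lambda$-slender module is totally slender.
\end{lemma}
\begin{proof}
Let $f:\prod_{i\in I}M_i\to N$ be a map to a $\lambda$-slender module. Call a subset $J$ of $I$ \emph{null} if $f$ vanishes on $\prod_{i\in J}M_i$. The null sets form an ideal. Given at most $\lambda$ pairwise disjoint subsets of $I$, we can group the factors accordingly, and we see that the union of all but finitely many of these subsets is null. This has two consequences. First, a union of at most $\lambda$ null sets is null. Second, the Boolean algebra of subsets of $I$ modulo null sets has no infinite family of disjoint non-zero elements, so it is finite. Its atoms determine finitely many $\lambda^+$-complete ultrafilters on $I$, and a set is null precisely when it belongs to none of them. These ultrafilters are principal, so some cofinite set is null.
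\end{proof}

Let $V_\lambda$ be a $\Qbb$-vector space of dimension $\lambda$, and let $S_\lambda$ be its ring of linear endomorphisms, acting on the right. Evaluation on a basis gives an isomorphism of right modules $S_\lambda\cong(V_\lambda)^\lambda$. In particular, $(V_\lambda)^J$ is projective whenever $|J|\leq\lambda$. The module $V_\lambda$ is simple, and its endomorphism ring is $\Qbb$.

\begin{lemma}\label{slender}
\begin{enumerate}
\item A countable torsion-free $\Qbb[t]$-module $N$ with $\bigcap_nNt^n=0$ is $\aleph_0$-slender.
\item Every direct sum $N$ of copies of $V_\lambda$ is a $\lambda$-slender $S_\lambda$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $f:\prod_{m<\omega}M_m\to N$ does not factor through a finite product. For each $n$ choose $y_n\in\prod_{m\geq n}M_m$ with $f(y_n)\neq0$. By the assumptions on $N$, there are natural numbers $e_0<e_1<\dots$ such that $f(y_n)t^{e_n}\notin Nt^{e_{n+1}}$. For $J\subseteq\omega$, the sum $y_J=\sum_{n\in J}y_nt^{e_n}$ is finite in each coordinate. If $n$ is the first place where $J$ and $J'$ differ, then $f(y_J)-f(y_{J'})$ is congruent to $\pm f(y_n)t^{e_n}$ modulo $Nt^{e_{n+1}}$. So the uncountably many elements $f(y_J)$ are distinct, a contradiction.

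(2) Write $V=V_\lambda$ and $S=S_\lambda$. A homomorphism $S\to N$ has the form $s\mapsto ns$, and $ns$ depends only on the values of $s$ on finitely many basis vectors. Thus every homomorphism $V^\lambda\to N$ factors through a finite product. For $|I|\leq\lambda$, the same follows for homomorphisms from $S^I\cong V^{\lambda\times I}$ to $N$.

Now let $f:\prod_{i\in I}M_i\to N$ with $|I|\leq\lambda$. For an element $y=(y_i)$, compose $f$ with the map $S^I\to\prod_iM_i$ given by $(s_i)\mapsto(y_is_i)$. We find that $f(y_i)=0$ for almost all $i$, and that $f(y)=\sum_if(y_i)$. As $y$ is arbitrary, $f$ vanishes on almost all $M_i$, and it factors through the product of the remaining ones.
\end{proof}

\subsection{Examples}
Let $W=\Qbb\langle x,y\rangle/(yx-xy-1)$ be the first Weyl algebra. The module $K_0=W/yW$ can be identified with $\Qbb[x]$, where $x$ acts by multiplication and $y$ acts as $-d/dx$. Its endomorphism ring is $\Qbb$, since only the constants are annihilated by $y$. Let $L_0=W[x^{-1}]$ be the Ore localisation at the powers of $x$. As $L_0$ is a domain, we have $\Hom_W(K_0,L_0)=0$.

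The module $L_0$ is the union of the free modules $x^{-n}W$. It therefore has a free resolution of length one, with generators $e_n$ and relations $e_n-e_{n+1}x$ for $n<\omega$. Taking the pushout along the map which sends each relation to $1\in K_0$, we obtain an exact sequence
\begin{equation}\label{weyl}
0\longrightarrow K_0\longrightarrow E_0\stackrel{\sigma_0}{\longrightarrow}L_0\longrightarrow 0.
\end{equation}
It does not split. Otherwise there would be polynomials $v_n$ with $v_n-v_{n+1}x=1$ for all $n$, and $v_0$ would equal the power series $\sum_nx^n$.

\begin{theorem}\label{counterexample}
\begin{enumerate}
\item If \textup{(PM)} fails, then over some ring there is a covering class which contains the projective modules and is closed under direct products, but which does not contain all flat modules. In particular, it is not closed under direct limits.
\item If there are no measurable cardinals, then such a class exists over the Weyl algebra $W$. Moreover, Enochs' conjecture then fails over the path algebra $\Lambda$, over $\Qbb$, of the quiver with two vertices and three parallel arrows.
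\end{enumerate}
\end{theorem}
\begin{proof}
(1) Choose an infinite cardinal $\lambda$ with no measurable cardinal above it. Put $V=V_\lambda$, $S=S_\lambda$ and $A=W\otimes_\Qbb S$. Since $V$ is a cyclic $S$-module with endomorphism ring $\Qbb$, the exact functor
$$-\otimes_\Qbb V:\Mod(W)\longrightarrow\Mod(A)$$
is fully faithful. It takes (\ref{weyl}) to a non-split sequence $0\to K\to E\stackrel{\sigma}{\to}L\to0$ with $\End_A(K)=\Qbb$ and $\Hom_A(K,L)=0$. The module $L$ is flat, being a direct limit of copies of the projective module $W\otimes_\Qbb V$.

As $S$-modules, $K$ and $L$ are direct sums of copies of $V$. By Lemmas \ref{los} and \ref{slender}(2) they are totally slender over $S$, and hence over $A$. It follows that $K$ satisfies (S) and that $\Hom_A(K^I,L)=0$ for all $I$. So $\mathscr{C}_\sigma$ is covering by Proposition \ref{universal}(1). It contains the projective modules because $\sigma$ is surjective, and it does not contain $L$ because $\sigma$ does not split. Finally, a map from a product of modules in $\mathscr{C}_\sigma$ to $L$ factors through a finite product, and therefore through $\sigma$.

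(2) Lemma \ref{slender}(1), with $t=x-1$, applies to $K_0=\Qbb[x]$ and to $L_0$, which is a free right $\Qbb[x,x^{-1}]$-module of countable rank. So $K_0$ and $L_0$ are totally slender by Lemma \ref{los}, and the argument above applies directly to $\sigma_0$.

Sending a $W$-module $N$ to the representation with $N$ at both vertices and with linear maps $1,x,y$ defines a fully faithful exact functor $F:\Mod(W)\to\Mod(\Lambda)$. It preserves products and direct limits. Hence Proposition \ref{universal}(1) applies to $F(\sigma_0)$. The covering class $\mathscr{C}_{F(\sigma_0)}$ contains $F(W)$, but not the direct limit $F(L_0)$ of copies of $F(W)$.
\end{proof}

For a class of the form ${}^{\perp_1}K$ we must also control the extensions of $K^I$ by $K$. This can be done with the help of a strongly compact cardinal.

\begin{theorem}\label{cotorsion example}
Assume that there is a strongly compact cardinal and that \textup{(PM)} fails. Then, for a suitable $\lambda$, the class ${}^{\perp_1}V_\lambda$ is covering in $\Mod(S_\lambda)$ and is not closed under direct limits. Thus Enochs' conjecture fails for the left class of a cotorsion pair.
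\end{theorem}
\begin{proof}
Let $\kappa$ be strongly compact, let $\nu\geq\kappa$ be an upper bound for the measurable cardinals, and put $\lambda=2^\nu$, $V=V_\lambda$ and $S=S_\lambda$. By Lemmas \ref{los} and \ref{slender}(2), $V$ satisfies (S). We claim that every exact sequence $0\to V\to E\to V^I\to0$ splits.

Let $P$ be the set of partitions of $I$ into at most $\lambda$ blocks, and write $\pp\leq\qq$ if $\qq$ refines $\pp$. Since $\lambda^\kappa=\lambda$, any $\kappa$ elements of $P$ have an upper bound. By strong compactness there is a countably complete ultrafilter $\Ucal$ on $P$ which contains the set $\{\rr\mid\rr\geq\pp\}$ for every $\pp$.

As $|V|=\lambda$, the module $V^I$ is the directed union of the submodules $V^\pp$ of functions that are constant on the blocks of $\pp$. These are projective, so we can choose sections $s_\pp:V^\pp\to E$. By (S), we have $\Hom_S(V^\pp,V)=\Qbb^{(\pp)}$. For $\pp\leq\qq$, the restriction map $\Qbb^{(\qq)}\to\Qbb^{(\pp)}$ is induced by the map $\rho:\qq\to\pp$ which sends a block to the block containing it. The elements $c_{\pp\qq}=s_\qq|_{V^\pp}-s_\pp$ of $\Qbb^{(\pp)}$ satisfy
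$$c_{\pp\rr}=c_{\pp\qq}+\rho(c_{\qq\rr})\qquad(\pp\leq\qq\leq\rr).$$

Let $\pp^*\supseteq\pp$ be the ultrapower of the set $\pp$ with respect to $\Ucal$. Since $\Qbb$ is countable and $\Ucal$ is countably complete, the ultrapower of $\Qbb^{(\pp)}$ is naturally isomorphic to $\Qbb^{(\pp^*)}$. Let $b_\pp\in\Qbb^{(\pp^*)}$ be the class of the family $(c_{\pp\rr})_{\rr\geq\pp}$. Denoting all maps induced by $\rho$ by the same letter, we obtain
\begin{equation}\label{cocycle}
b_\pp=c_{\pp\qq}+\rho(b_\qq)\qquad(\pp\leq\qq).
\end{equation}
Write $b_\pp=b'_\pp+b''_\pp$, with $b'_\pp$ supported on $\pp$ and $b''_\pp$ supported on $\pp^*\setminus\pp$. Let $F_\pp$ be the finite support of $b''_\pp$. By (\ref{cocycle}), the difference $b''_\pp-\rho(b''_\qq)$ is supported on $\pp$, so $F_\pp\subseteq\rho(F_\qq)$. Thus $|F_\pp|$ is a non-decreasing function of $\pp$. Countable subsets of $P$ have upper bounds, so this function attains its maximum at some $\pp_0$.

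For $\pp_0\leq\pp\leq\qq$ we then have $\rho(F_\qq)=F_\pp$, which is disjoint from $\pp$. Hence $\rho(b''_\qq)=b''_\pp$, and (\ref{cocycle}) becomes $b'_\pp=c_{\pp\qq}+\rho(b'_\qq)$. This says that the sections $s_\pp+b'_\pp$, for $\pp\geq\pp_0$, are compatible. Their union splits the sequence, as claimed.

By Proposition \ref{universal}(2), the class ${}^{\perp_1}V$ is covering. It contains the modules $V^\omega/V^n\cong V^\omega$. It does not contain their direct limit $V^\omega/V^{(\omega)}$, because by (S) the summation map $V^{(\omega)}\to V$ does not extend to $V^\omega$.
\end{proof}

\section{Covers and measurable cardinals}

We now turn to the positive results. In the first two subsections, $A$ is an arbitrary ring and $\Xcal$ is an arbitrary covering class. All covers are $\Xcal$-covers. We choose a cover $C(M)\to M$ for each module $M$ under consideration and denote its kernel by $K(M)$.

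\subsection{Covers of large direct sums}\label{large sums}
Fix a cover $\pi:X\to N$ with kernel $K$, and a cover $\varepsilon:Q\to K$. For a set $I$, let
$$\gamma_I:C_I\longrightarrow Q^I$$
be a cover of $Q^I$. The following lemma is the only place where measurability, rather than inaccessibility, is used.

\begin{lemma}\label{key}
Let $\kappa>|X|$ be a measurable cardinal and let $B$ be a set of cardinality $\kappa$. There are maps $g_b:C_B\to Q$, for $b\in B$, with the following properties.
\begin{enumerate}
\item If $e:Q\to C_B$ is a map such that $\gamma_Be$ is the inclusion of the $b$-th factor, then $g_be$ is an automorphism.
\item If $s:T\to C_B$ is a map and $|\Hom_A(T,Q)|<\kappa$, then $g_bs$ is radical for all $b$ outside a set of cardinality less than $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be the preimage of $N^{(B)}$ under $\pi^B:X^B\to N^B$, and let $q:Z\to N^{(B)}$ be the induced map. Its kernel is $K^B$. For a map $f$ with values in $Z$, we write $f_b$ for its $b$-th component. Take covers
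$$\rho:C(N^{(B)})\to N^{(B)}\qquad\text{and}\qquad\zeta:C(Z)\to Z.$$
Lifting each component of $\rho$ along $\pi$, we find $a:C(N^{(B)})\to Z$ with $qa=\rho$. We also choose
$$r:C(Z)\to C(N^{(B)})\quad\text{with}\quad\rho r=q\zeta,\qquad i:C_B\to C(Z)\quad\text{with}\quad\zeta i=\varepsilon^B\gamma_B.$$
Then $\rho ri=0$. So $ri$ is radical by Lemma \ref{covers}(1), and $ari$ takes values in $K^B$. We choose $g_b:C_B\to Q$ such that $\varepsilon g_b=a_bri$.

(1) Let $j:X\to C(Z)$ be a map such that $\zeta j$ is the inclusion of the $b$-th factor. The endomorphism $\tau=a_brj$ of $X$ satisfies $\pi\tau=\pi$. By Lemma \ref{covers}(2), it restricts to an automorphism of $K$, and there is an automorphism $\tau'$ of $Q$ with $\varepsilon\tau'=\tau\varepsilon$.

The map $h=ie-j\varepsilon:Q\to C(Z)$ satisfies $\zeta h=0$, so it is radical. Since $qar=q\zeta$, the map $a_br-\zeta_b$ takes values in $K$, and it equals $\varepsilon t$ for some $t:C(Z)\to Q$. Now
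$$\varepsilon g_be=a_brj\varepsilon+a_brh=\tau\varepsilon+(a_br-\zeta_b)h=\varepsilon(\tau'+th).$$
By Lemma \ref{covers}(1) we get $g_be\equiv\tau'+th\equiv\tau'$. So $g_be$ is an automorphism.

(2) Suppose the statement fails. As $\kappa$ is regular, there are a non-radical map $f:T\to Q$ and a subset $B'\subseteq B$ of cardinality $\kappa$ such that $g_bs=f$ for all $b\in B'$. Choose a non-principal $\kappa$-complete ultrafilter $\Ucal$ on $B$ containing $B'$. Since $|X|<\kappa$, each element of $X^B$ is constant on a set in $\Ucal$, and taking this constant value defines a homomorphism $\ell:X^B\to X$. Almost all components of an element of $Z$ lie in $K$, so $\ell(Z)\subseteq K$. Hence $\ell a=\varepsilon a'$ for some $a':C(N^{(B)})\to Q$.

For all $b\in B'$ we have $a_bris=\varepsilon f$. Therefore $\varepsilon f=\ell aris=\varepsilon a'ris$, and $f\equiv a'ris$. Since $ri$ is radical, so is $f$, a contradiction.
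\end{proof}

We transfer this information from $\kappa$ to small index sets by diagonalising along a tree. Trees of this kind are familiar from the theory of almost free modules and from \v{S}aroch's tree modules (\cite{EM,S1}).

\begin{proposition}\label{functional}
Assume \textup{(PM)}, and let $\mu$ be a limit ordinal. For $\alpha<\mu$, let $p_\alpha:Q^\mu\to Q^\alpha$ be the projection. There is a map $\varphi:C_\mu\to Q$ such that
$$\Phi_\alpha=(p_\alpha\gamma_\mu,\ \varepsilon\varphi):C_\mu\longrightarrow Q^\alpha\oplus K$$
is an $\Xcal$-precover for every $\alpha<\mu$.
\end{proposition}
\begin{proof}
Choose a measurable cardinal $\kappa$ larger than $\mu$, $|X|$, $|\End_A(Q)|$ and all $|\Hom_A(C_\alpha,Q)|$ with $\alpha<\mu$. The set $B$ of all functions $\mu\to\kappa$ has cardinality $\kappa$. Let $(g_b)_{b\in B}$ be as in Lemma \ref{key}.

For distinct $b,c\in B$, let $\Delta(b,c)<\mu$ be the first place where they differ. Define $z_b:Q^\mu\to Q^B$ by
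$$z_b(x)_c=x_{\Delta(b,c)}\quad\text{for }c\neq b,\qquad z_b(x)_b=0.$$
We regard $Q^\alpha$ as a submodule of $Q^\mu$, extending sequences by zero. For $x\in Q^\alpha$, the component $z_b(x)_c$ vanishes if $c|_\alpha=b|_\alpha$, and otherwise $\Delta(b,c)$ is determined by $b|_\alpha$ and $c$. So the restriction of $z_b$ to $Q^\alpha$ depends only on $s=b|_\alpha$, and we denote it by $z_s$.

For each $\alpha<\mu$ and each function $s:\alpha\to\kappa$, choose $\tilde z_s:C_\alpha\to C_B$ with $\gamma_B\tilde z_s=z_s\gamma_\alpha$. Choose also $d_B:Q\to C_B$ such that $\gamma_Bd_B$ is the diagonal map. By Lemma \ref{key}(2), the set
$$B_s=\{c\in B\mid g_c\tilde z_s\text{ is not radical, or }g_cd_B\text{ is not radical}\}$$
has cardinality less than $\kappa$. We can therefore define $b\in B$ recursively in such a way that $b(\alpha)\neq c(\alpha)$ for all $c\in B_{b|_\alpha}$. Then $b$ lies in none of the sets $B_{b|_\alpha}$, that is,
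\begin{equation}\label{branch}
g_bd_B\equiv0\qquad\text{and}\qquad g_b\tilde z_{b|_\alpha}\equiv0\quad\text{for all }\alpha<\mu.
\end{equation}

Choose $\tilde z:C_\mu\to C_B$ with $\gamma_B\tilde z=z_b\gamma_\mu$, and put $\varphi=g_b\tilde z$. Let $d:Q\to C_\mu$ be a lift of the diagonal map, and let $e:Q\to C_B$ be a lift of the inclusion of the $b$-th factor. By the definition of $z_b$, we have $\gamma_B\tilde zd=\gamma_B(d_B-e)$. Lemma \ref{covers}(1) and (\ref{branch}) give
$$\varphi d\equiv g_bd_B-g_be\equiv-g_be.$$
So $\varphi d$ is an automorphism by Lemma \ref{key}(1).

Now fix $\alpha<\mu$. Lift the inclusion $Q^\alpha\to Q^\mu$ and the projection $p_\alpha$ to maps $j:C_\alpha\to C_\mu$ and $p:C_\mu\to C_\alpha$. Then $pj$ is an automorphism, since $\gamma_\alpha pj=\gamma_\alpha$. Further, $\tilde zj\equiv\tilde z_{b|_\alpha}$ by Lemma \ref{covers}(1), so $\varphi j$ is radical by (\ref{branch}). It follows that the endomorphism
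$$\begin{pmatrix}p\\ \varphi\end{pmatrix}\begin{pmatrix}j&d\end{pmatrix}\equiv\begin{pmatrix}pj&pd\\0&\varphi d\end{pmatrix}$$
of $C_\alpha\oplus Q$ is invertible. Thus $(p,\varphi):C_\mu\to C_\alpha\oplus Q$ is a split epimorphism. Its composition with the precover $\gamma_\alpha\oplus\varepsilon$ is $\Phi_\alpha$.
\end{proof}

\subsection{Chains of direct summands}
Let $\delta$ be an ordinal. We call a submodule $D$ of $Y$ a \textbf{$\delta$-summand} if it is the union of an ascending chain $(D_\alpha)_{\alpha<\delta}$ of direct summands of $Y$. The chain need not be continuous. The relevance of such locally split submodules to Enochs' conjecture is known from \cite{BPS,S2}. Consider the following condition on $\Xcal$.
\begin{enumerate}
\item[($\mathrm{Q}_\delta$)] If $D$ is a $\delta$-summand of a module $Y$ in $\Xcal$, then $Y/D$ lies in $\Xcal$.
\end{enumerate}
It holds when $\delta$ is zero or a successor, by Lemma \ref{covers}(4).

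\begin{lemma}\label{reduction}
If $(\mathrm{Q}_\delta)$ holds for all $\delta$, then $\Xcal$ is closed under direct limits.
\end{lemma}
\begin{proof}
By Iwamura's lemma, it suffices to consider direct systems $(X_\alpha)_{\alpha<\delta}$ in $\Xcal$ indexed by ordinals (see \cite[1.6 and 1.7]{AR}). The kernel of the canonical map $\bigoplus_{\alpha<\delta}X_\alpha\to\varinjlim X_\alpha$ is the union of the kernels of the split epimorphisms $\bigoplus_{\beta\leq\alpha}X_\beta\to X_\alpha$. So it is a $\delta$-summand of a module in $\Xcal$.
\end{proof}

We say that a module $M$ is \textbf{$\delta$-injective} if, for every $Y$ in $\Xcal$ and every $\delta$-summand $D$ of $Y$, each map $D\to M$ extends to $Y$. This property passes to direct products and direct summands.

\begin{lemma}\label{extension}
Assume $(\mathrm{Q}_\delta)$.
\begin{enumerate}
\item $K(M)$ is $\delta$-injective for every module $M$.
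\item Let $\Phi:C\to M$ be an $\Xcal$-precover with $\delta$-injective kernel, and let $D$ be a $\delta$-summand of a module $Y$ in $\Xcal$. Given $f:Y\to M$ and $\psi:D\to C$ with $\Phi\psi=f|_D$, there is an extension $\psi':Y\to C$ of $\psi$ with $\Phi\psi'=f$.
\item If $M$ is $\delta$-injective, then so is $C(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\pi:C(M)\to M$ be the cover, let $D=\bigcup_{\alpha<\delta}D_\alpha$ be a $\delta$-summand of $Y\in\Xcal$, and let $u:D\to K(M)$ be a map. The graph of $-u|_{D_\alpha}$ is a direct summand of $Y\oplus C(M)$. So the graph $D'$ of $-u$ is a $\delta$-summand, and $(Y\oplus C(M))/D'$ lies in $\Xcal$. The map $(0,\pi)$ vanishes on $D'$. Lifting the induced map along $\pi$, we obtain $f:Y\to C(M)$ and $g:C(M)\to C(M)$ such that
$$\pi f=0,\qquad\pi g=\pi,\qquad f|_D=gu.$$
By Lemma \ref{covers}(2), $g$ is an automorphism which maps $K(M)$ onto itself. Thus $g^{-1}f:Y\to K(M)$ extends $u$.

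(2) Choose $f':Y\to C$ with $\Phi f'=f$. Extend $\psi-f'|_D:D\to\Ker(\Phi)$ to $Y$, and add the extension to $f'$.

(3) Given $\psi:D\to C(M)$, extend its composition with the cover to a map $Y\to M$, and apply (1) and (2).
\end{proof}

\subsection{Closure under direct limits}
We can now prove Enochs' conjecture under a hypothesis which includes both closure properties mentioned in the introduction.

\begin{theorem}\label{positive}
Assume \textup{(PM)}. Let $\Xcal$ be a covering class over an arbitrary ring $A$, and suppose that
\begin{equation}\label{hypothesis}
\Ext^1_A(\Xcal,K(Q^I))=0\quad\text{for all $Q$ in $\Xcal$ and all sets $I$}.
\end{equation}
Then $\Xcal$ is closed under direct limits. In particular, this holds for every covering class which is closed under extensions or under direct products.
\end{theorem}
\begin{proof}
If $\Xcal$ is closed under extensions, then (\ref{hypothesis}) holds by Lemma \ref{covers}(5). If it is closed under products, then $K(Q^I)=0$. So it is enough to prove the first assertion.

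By Lemma \ref{reduction} and transfinite induction, we have to prove $(\mathrm{Q}_\mu)$ for a limit ordinal $\mu$, assuming $(\mathrm{Q}_\delta)$ for all $\delta<\mu$. Let $(D_\alpha)_{\alpha<\mu}$ be an ascending chain of direct summands of a module $Y$ in $\Xcal$, with retractions $r_\alpha:Y\to D_\alpha$ and union $D$. Put $N=Y/D$ and let $\pi:X\to N$ be a cover. We use the notation of Subsection \ref{large sums} for this cover, and we take $\varphi$ and $\Phi_\alpha$ from Proposition \ref{functional}.

Lift the projection $Y\to N$ to a map $l:Y\to X$. Its restriction to $D$ is a map $u:D\to K$. Since $\pi$ is surjective, it suffices to show that $K=0$.

\smallskip
\underline{Step 1.} \emph{The kernel of each $\Phi_\alpha$ is $\delta$-injective for all $\delta<\mu$.}
By Lemma \ref{extension}(1) and (3), the modules $K$, $Q$, $Q^\mu$ and $C_\mu$ are $\delta$-injective. By Lemma \ref{covers}(3), $\Ker(\Phi_\alpha)$ is isomorphic to the direct sum of $K(Q^\alpha\oplus K)$ and a direct summand of $C_\mu$. Both are $\delta$-injective.

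\smallskip
\underline{Step 2.} \emph{There are maps $\psi:D\to C_\mu$ and $w:Y\to Q^\mu$ with $\varepsilon\varphi\psi=u$ and $\gamma_\mu\psi=w|_D$.}
For $\beta<\mu$, let $\theta_\beta:C_\mu\to Q$ be the $\beta$-th component of $\gamma_\mu$. We construct recursively maps $\psi_\alpha:D_\alpha\to C_\mu$, each extending the previous ones, and we put
$$w_\alpha=\theta_\alpha\psi_\alpha r_\alpha:Y\longrightarrow Q.$$
We require that
\begin{equation}\label{recursion}
\varepsilon\varphi\psi_\alpha=u|_{D_\alpha}\qquad\text{and}\qquad\theta_\beta\psi_\alpha=w_\beta|_{D_\alpha}\quad\text{for all }\beta<\alpha.
\end{equation}
Notice that the second equation also holds for $\beta\geq\alpha$ as soon as $\psi_\beta$ is defined, because $r_\beta$ is the identity on $D_\alpha$ and $\psi_\beta$ extends $\psi_\alpha$.

Suppose that $\psi_\beta$ has been constructed for all $\beta<\alpha$. The union of these maps is a map $\psi_{<\alpha}$ on the $\alpha$-summand $\bigcup_{\beta<\alpha}D_\beta$ of the module $D_\alpha\in\Xcal$. By (\ref{recursion}) and the observation following it, $\Phi_\alpha\psi_{<\alpha}$ is the restriction of
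$$\big((w_\beta|_{D_\alpha})_{\beta<\alpha},\ u|_{D_\alpha}\big):D_\alpha\longrightarrow Q^\alpha\oplus K.$$
By Step 1 and Lemma \ref{extension}(2), the map $\psi_{<\alpha}$ extends to a map $\psi_\alpha$ satisfying (\ref{recursion}). This completes the recursion. We take $\psi=\bigcup_{\alpha<\mu}\psi_\alpha$ and $w=(w_\beta)_{\beta<\mu}$.

\smallskip
\underline{Step 3.} \emph{The module $K$ is zero.}
Let $K'=K(Q^\mu)$ be the kernel of $\gamma_\mu$. Choose $\tilde w:Y\to C_\mu$ with $\gamma_\mu\tilde w=w$. By Step 2, the map $u'=\psi-\tilde w|_D$ takes values in $K'$. The map $l'=l-\varepsilon\varphi\tilde w:Y\to X$ is again a lift of the projection $Y\to N$, and $l'|_D=\varepsilon\varphi u'$.

Let $0\to K'\to X'\stackrel{\pi'}{\to}N\to0$ be the pushout of $0\to D\to Y\to N\to0$ along $u'$. The maps $l'$ and $\varepsilon\varphi|_{K'}$ induce a map $h:X'\to X$ with
$$\pi h=\pi'\qquad\text{and}\qquad h|_{K'}=\varepsilon\varphi|_{K'}.$$
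By (\ref{hypothesis}) we have $\Ext^1_A(X,K')=0$, so there is $h':X\to X'$ with $\pi'h'=\pi$. Then $\pi hh'=\pi$, and by Lemma \ref{covers}(2) the map $hh'$ restricts to an automorphism of $K$. This automorphism is the composition
$$K\stackrel{h'}{\longrightarrow}K'\hookrightarrow C_\mu\stackrel{\varepsilon\varphi}{\longrightarrow}K.$$
The inclusion in the middle is radical by Lemma \ref{covers}(1). Thus $K$ has a radical automorphism, and $K=0$.
\end{proof}

Combining Theorems \ref{counterexample}(1) and \ref{positive}, we obtain the exact strength of Enochs' conjecture for classes closed under products.

\begin{theorem}\label{equivalence}
The following statements are equivalent.
\begin{enumerate}
\item There is a proper class of measurable cardinals.
\item Over every ring, each covering class closed under direct products is closed under direct limits.
\item Over every ring, each covering class closed under direct products or under extensions is closed under direct limits.
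\end{enumerate}
In particular, Enochs' conjecture implies \textup{(1)}.
\end{theorem}

Recall that a cotorsion pair $(\mathcal{A},\mathcal{B})$ is \textbf{perfect} if all modules have $\mathcal{A}$-covers and $\mathcal{B}$-envelopes, and \textbf{closed} if $\mathcal{A}$ is closed under direct limits. The second part of the next corollary determines, under (PM), when the dual Bongartz construction of Proposition \ref{universal}(2) can be made minimal.

\begin{corollary}\label{cotorsion}
Assume \textup{(PM)}, and let $A$ be a ring.
\begin{enumerate}
\item For a cotorsion pair $(\mathcal{A},\mathcal{B})$ in $\Mod(A)$, the class $\mathcal{A}$ is covering if and only if the pair is perfect, if and only if it is complete and closed.
\item Let $K$ be a module with $\Ext^1_A(K^I,K)=0$ for all sets $I$. Then ${}^{\perp_1}K$ is covering if and only if $K$ is pure-injective.
\end{enumerate}
\end{corollary}
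\begin{proof}
(1) If $\mathcal{A}$ is covering, then the pair is complete by the lemmas of Wakamatsu and Salce, and it is closed by Theorem \ref{positive}. Every complete and closed cotorsion pair is perfect. For these standard facts, see \cite[Chapter 5]{GT}.

(2) If $K$ is pure-injective, then ${}^{\perp_1}K$ is covering by a theorem of Eklof and Trlifaj (\cite{ET}). Conversely, if ${}^{\perp_1}K$ is covering, then it is closed under direct limits by Theorem \ref{positive}. It therefore contains $K^I/K^{(I)}$, which is a direct limit of powers of $K$. So the summation map $K^{(I)}\to K$ extends to $K^I$ for every set $I$. This property characterises pure-injective modules (\cite[Theorem 7.1]{JL}).
\end{proof}

\begin{remark}
(1) If ZFC is consistent, then so is ZFC together with the negation of Enochs' conjecture, since Theorem \ref{counterexample}(2) applies in the constructible universe. No large cardinals are needed for this conclusion.

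\smallskip
(2) Suppose that (PM) and the existence of a strongly compact cardinal are each consistent with ZFC. A model with a strongly compact cardinal $\kappa$ can be cut off at the first measurable cardinal above $\kappa$, if there is one, and it then satisfies the hypotheses of Theorem \ref{cotorsion example}. Together with Corollary \ref{cotorsion}(1), this shows that Enochs' conjecture for left classes of cotorsion pairs is independent of ZFC.

\smallskip
(3) Hypothesis (\ref{hypothesis}) is used only to construct the map $h'$ at the end of the proof of Theorem \ref{positive}. We do not know whether it can be removed. If it can, then Enochs' conjecture in full generality is equivalent to (PM).
\end{remark}

\end{document}
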